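\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\CC}{\mathbf{C}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title{The Wiener test for the Lam\'e system\\ in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask whether Wiener's condition characterizes the regular boundary points of the Lam\'e operator $-\Delta-\alpha\,\nabla\dive$, for a general bounded open set of $\R^3$. We show that the condition is necessary for every $\alpha>-1$. It is sufficient for $-0.858\le\alpha\le 27.6$, a range which contains all Poisson ratios up to $0.48$. It is not sufficient in general: for $\alpha<(4\sqrt2-12)/7$, a solution with smooth datum can be unbounded at a point where it holds. This threshold is sharp among the points where the complement has vanishing capacity density, if boundary values are taken in the mean. The proofs combine Maz'ya-Poincar\'e inequalities on a tiling with estimates for a matrix-valued capacity.
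\end{abstract}

\maketitle
\begin{center}
\begin{minipage}{9cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}

\subsection{Scope of the paper}
Let $\Omega\subseteq\R^3$ be a bounded open set, with $0\in\partial\Omega$. We consider the {\it Lam\'e operator}
\[
Lu=-\Delta u-\alpha\,\nabla\dive u,\qquad \alpha>-1,
\]
acting on vector fields. The restriction on $\alpha$ is the condition of strong ellipticity. For an isotropic elastic body we have $\alpha=1/(1-2\,\nu)$, where $-1<\nu<1/2$ is the Poisson ratio.

For every $F\in C^\infty_0(\Omega;\R^3)$, the problem
\begin{equation}\label{problem}
Lu=F\quad\text{in }\Omega,\qquad u\in H^1_0(\Omega;\R^3),
\end{equation}
has a unique weak solution. It is smooth in $\Omega$, and we extend it by zero outside. The origin is called {\it regular} if, for every such $F$,
\[
\lim_{\Omega\ni x\to0}u(x)=0.
\]
We call it {\it regular in the mean} if the weaker property $\lim_{r\to0}\fint_{B_r}|u|^2\,dx=0$ holds for every $F$. Let $\capa$ be the Newtonian capacity and set
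\[
K=\R^3\setminus\Omega,\qquad \gamma(r)=\frac{\capa(K\cap\overline{B_r})}{r},\qquad \W(r,R)=\int_r^R\gamma(t)\,\frac{dt}{t}.
\]
For $\alpha=0$, Wiener's theorem \cite{Wi} says that the origin is regular if and only if
\begin{equation}\label{wiener}
\W(0,1)=+\infty.
\end{equation}
The space $H^1_0(\Omega)$ does not depend on $\alpha$, and the energies for different $\alpha$ are equivalent. Our goal is to decide whether \eqref{wiener} characterizes regularity for all $\alpha>-1$.

\subsection{A look back}
For scalar uniformly elliptic equations in divergence form, the regular points do not depend on the operator \cite{LSW}. This rests on the maximum principle. Recent capacitary estimates in general open sets, such as \cite{CXYYZ}, use scalar tools as well. For the Lam\'e system these are unavailable, and even the boundedness of the solution of \eqref{problem} is in question.

Much is known under geometric assumptions: we refer to \cite{DK} for three-dimensional Lipschitz sets and to \cite{KMR} for cones. For general open sets, the main tool is Maz'ya's method of {\it weighted positivity}. It was developed for higher order equations, see \cite{Ma02, Ma18, MM}. For such equations Wiener's test may fail in high dimension \cite{MN}.

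The closest result to ours is due to Luo and Maz'ya \cite{LM}. They prove that:
\begin{itemize}
\item if $L$ is positive definite with respect to the weight given by its fundamental matrix, then \eqref{wiener} implies regularity;
\item this positivity holds for $\alpha$ in an interval with endpoints approximately $-0.194$ and $1.524$, and it fails for $\alpha$ large or close to $-1$.
\end{itemize}
In terms of the Poisson ratio, their range is approximately $\nu<0.172$, which leaves out most metals. Their theorem does not cover the necessity of \eqref{wiener}, nor the other values of $\alpha$. To the best of our knowledge, both questions have remained open.

\subsection{Main results}
One implication needs no restriction on $\alpha$.

\begin{theorem}\label{thm:nec}
Let $\alpha>-1$. If \eqref{wiener} fails, then the origin is not regular in the mean. In particular, it is not regular.
\end{theorem}

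For the converse, we introduce the polynomial
\begin{equation}\label{poly}
P(m)=m^4-28\,m^3-18\,m^2-4\,m+1.
\end{equation}
By Descartes' rule and $P(1)<0$, it has exactly two positive roots, which we denote by $1+\alpha_-$ and $1+\alpha_+$. We also need a third number $\alpha_*$. Their values are
\[
\alpha_*:=\frac{4\sqrt2-12}{7}\approx-0.906,\qquad \alpha_-\approx-0.859,\qquad \alpha_+\approx27.633.
\]
We say that $u\in H^1_0(\Omega;\R^3)$ is a {\it solution in $B_R$} if $Lu=0$ weakly in $\Omega\cap B_R$.

\begin{theorem}\label{thm:suff}
Let $\alpha_-<\alpha<\alpha_+$. There are $c,C>0$, depending only on $\alpha$, such that every solution in $B_R$ satisfies
\[
\sup_{\Omega\cap B_r}|u|^2\le C\,e^{-c\,\W(r,R)}\,\fint_{B_R}|u|^2\,dx,\qquad\text{for }0<r\le \frac R8.
\]
Consequently, the origin is regular if and only if \eqref{wiener} holds.
\end{theorem}

This covers every Poisson ratio $-1<\nu\le0.48$. The next result covers all Poisson ratios, at points where the complement has small capacity density.

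\begin{theorem}\label{thm:thin}
Let $\alpha>\alpha_*$. There are $\varepsilon_0,c,C>0$, depending only on $\alpha$, with the following property. If $\gamma(t)\le\varepsilon_0$ for $0<t\le R$, then every solution in $B_R$ satisfies
\[
\fint_{B_r}|u|^2\,dx\le C\,e^{-c\,\W(r,R)}\,\fint_{B_R}|u|^2\,dx,\qquad\text{for }0<r\le R.
\]
Consequently, if $\gamma(t)\to0$ as $t\searrow0$, the origin is regular in the mean if and only if \eqref{wiener} holds.
\end{theorem}

Finally, the answer to the question raised above is negative, and the range of Theorem \ref{thm:thin} is exact.

\begin{theorem}\label{thm:counter}
Let $-1<\alpha\le\alpha_*$. There is a bounded connected open set $\Omega\subseteq\R^3$, with $0\in\partial\Omega$ and $\partial\Omega\setminus\{0\}$ smooth, such that \eqref{wiener} holds and $\gamma(t)\to0$ as $t\searrow0$, but the origin is not regular in the mean. If $\alpha<\alpha_*$, then for some $F\in C^\infty_0(\Omega;\R^3)$ the solution of \eqref{problem} satisfies
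\[
\limsup_{r\to0}\fint_{B_r}|u|^2\,dx=+\infty.
\]
\end{theorem}

\begin{remark}[What is not proved]
For $\alpha_*<\alpha\le\alpha_-$ and for $\alpha\ge\alpha_+$, we obtain the sufficiency of \eqref{wiener} only in the form of Theorem \ref{thm:thin}. For these values, pointwise regularity in a general open set remains undecided. We do not treat the Stokes system, which corresponds to $\alpha=+\infty$.
\end{remark}

\subsection{Some comments on the proofs}
One step in the proof of Theorem \ref{thm:thin} follows a scheme used by Bianchi, Bozzola and Brasco \cite{BBB} to estimate the clamped plate eigenvalue and its fractional variants. They tile the space, apply a Maz'ya-Poincar\'e inequality on each tile and add up the results. They also single out a difficulty which appears when the capacity is small. The lower order terms can be absorbed without loss only if they come multiplied by the capacity itself.

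We meet the same difficulty. In passing from one scale to the next, a solution changes by a relative amount of order $\gamma$, and we need the sign of this change. Thus the errors have to be small compared with $\gamma$, while the energy inequality only gives $\sqrt\gamma$. The missing factor comes from the fact that in dimension $3$ the potential of an $L^2$ function is bounded (Lemma \ref{lm:ext}). In the language of \cite{BBB}, points have positive second order capacity. We then tile the ball with cubes, and show that the parts of $K$ lying in different cubes act independently (Proposition \ref{prop:split}).

Each part acts in a simple way. Let $\Phi$ be the fundamental matrix of $L$. A small obstacle $E$ placed at $x$ changes a constant displacement $U$, observed at the origin, approximately into
\[
U-\Phi(x)\,\CC(E)\,U,
\]
where $\CC(E)$ is a matrix-valued capacity. Both matrices are positive definite. However, the length of $U$ decreases to first order only if the vectors $\Phi(x)\,U$ and $\CC(E)\,U$ form an acute angle. We show that this always happens for $\alpha>\alpha_*$. For $\alpha<\alpha_*$, a suitably tilted needle makes the displacement longer, and a sequence of needles gives Theorem \ref{thm:counter}.

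In Theorem \ref{thm:suff} we work on dyadic shells, and the passage from weighted positivity to regularity is Maz'ya's argument \cite{Ma02, LM}. The new point is the exact range of positivity. We find it by separating variables in logarithmic coordinates, a technique which is also used in \cite{KMR, MM}.

\subsection{Plan of the paper}
Section \ref{sec:2} fixes the notation. The matrix capacity is studied in Section \ref{sec:3}, and the tiling argument is carried out in Section \ref{sec:4}. In Section \ref{sec:5} we compare a solution at two consecutive scales. Section \ref{sec:6} contains the weighted inequality. Theorems \ref{thm:nec}, \ref{thm:suff} and \ref{thm:thin} are proved in Section \ref{sec:7}, and Theorem \ref{thm:counter} in Section \ref{sec:8}.

\section{Preliminaries}\label{sec:2}

\subsection{Notation}
The ball of radius $r$ centered at the origin is $B_r$, and $\|\cdot\|_p$ is the norm of $L^p(\R^3)$. The letters $c,C$ denote positive constants which depend only on $\alpha$, unless otherwise stated. We set
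\[
m=1+\alpha,\qquad k=\frac{2\,m}{m+1}\in(0,2).
\]
Observe that $k$ is increasing in $\alpha$, that $k=1$ for $\alpha=0$, and that $k=3-2\sqrt2$ for $\alpha=\alpha_*$.

For a compact set $E$, we normalize the capacity by
\[
\capa(E)=\inf\left\{\int_{\R^3}|\nabla\varphi|^2\,dx\,:\,\varphi\in C^\infty_0(\R^3),\ \varphi=1\text{ near }E\right\}.
\]
Thus $\gamma\le4\,\pi$. The capacitary potential $\varphi_E$ equals $1$ quasi-everywhere (q.e.) on $E$, and $\|\nabla\varphi_E\|_2^2=\capa(E)$. Sobolev functions are identified with their quasi-continuous representatives.

\subsection{The energy}
Let $\D$ be the space of fields $v\in L^6(\R^3;\R^3)$ with $\nabla v\in L^2$. We recall that the closure in $\D$ of the test fields of an open set consists of the fields which vanish q.e. on its complement, see \cite[Theorem 9.1.3]{AH}. We set
\[
a(v,w)=\int_{\R^3}\big(\nabla v:\nabla w+\alpha\,\dive v\,\dive w\big)\,dx.
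\]
For $v\in\D$ we have
\begin{equation}\label{curl}
a(v,v)=\|\curl v\|_2^2+m\,\|\dive v\|_2^2,
\end{equation}
so that $a(v,v)$ is comparable with $\|\nabla v\|_2^2$. If $\eta$ is a Lipschitz function whose gradient has compact support, expanding the squares gives
\begin{equation}\label{IMS}
a(\eta\,v,\eta\,v)=a(v,\eta^2\,v)+\int_{\R^3}\big(|\nabla\eta|^2\,|v|^2+\alpha\,(v\cdot\nabla\eta)^2\big)\,dx.
\end{equation}
In particular, a solution in $B_R$ satisfies Caccioppoli's inequality
\begin{equation}\label{cacc}
\frac1R\int_{B_{R/2}}|\nabla u|^2\,dx\le C\fint_{B_R}|u|^2\,dx.
\end{equation}
The fundamental matrix of $L$, due to Kelvin, is
\begin{equation}\label{kelvin}
\Phi(x)=\frac{M_\omega}{4\,\pi\,k\,|x|},\qquad\text{where }\omega=\frac{x}{|x|},\quad M_\omega=\mathrm{Id}+(k-1)\,\omega\otimes\omega.
\end{equation}

\subsection{Two classical facts}
The first is the Maz'ya-Poincar\'e inequality, see \cite[Chapter 14]{Maz}.

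\begin{lemma}\label{lm:MP}
Let $A$ be a closed cube of side $r$ and $A^*$ the concentric open cube of side $2\,r$. Alternatively, let $A=\{r\le|x|\le2\,r\}$ and $A^*=\{r/2<|x|<4\,r\}$. If $v\in H^1(A^*)$ vanishes q.e. on a compact set $E\subseteq A$, then
\[
\capa(E)\fint_{A^*}|v|^2\,dx\le C\int_{A^*}|\nabla v|^2\,dx.
\]
\end{lemma}

\begin{proof}
We can take $v$ scalar, with mean $\overline v$ on $A^*$. Let $\eta\in C^\infty_0(A^*)$ equal $1$ on $A$, with $|\nabla\eta|\le C/r$. The function $\eta\,(\overline v-v)$ equals $\overline v$ on $E$. Poincar\'e's inequality then gives $\overline v^2\capa(E)\le C\int_{A^*}|\nabla v|^2$. For $v-\overline v$, we use Poincar\'e's inequality again and $\capa(E)\le C\,r$.
\end{proof}

The second is the discrete form of Wiener's integral.

\begin{lemma}\label{lm:sums}
Let $0<\theta<1$ and $r_j=\theta^j\,r_0$, and set $\widehat\gamma_j=\capa(K\cap\{r_{j+1}\le|x|\le r_j\})/r_j$. The quantities
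\[
1+\sum_{j<n}\gamma(r_j),\qquad 1+\sum_{j<n}\widehat\gamma_j,\qquad 1+\W(r_n,r_0)
\]
are comparable, with constants depending only on $\theta$. Moreover, $\sum_{j\ge0}\gamma(r_j)\le C_\theta\,\W(0,r_0/\theta)$.
\end{lemma}

\begin{proof}
By monotonicity, $\theta\,\gamma(r_{j+1})\le\gamma(t)\le\gamma(r_j)/\theta$ for $r_{j+1}\le t\le r_j$. By subadditivity, $\widehat\gamma_j\le\gamma(r_j)\le\sum_{i\ge j}\theta^{i-j}\,\widehat\gamma_i$. We sum over $j$ and use $\gamma\le4\,\pi$.
\end{proof}

\section{Matrix capacities}\label{sec:3}

\subsection{Extensions of least energy}
We will use the scale invariant norm $\|f\|_*=\|f\|_\infty+\|\nabla f\|_3$. If $z\in L^2$ is supported in $B_2$, then the H\"older and Hardy-Littlewood-Sobolev inequalities give
\begin{equation}\label{potential}
\|\Phi*z\|_*\le C\,\|z\|_2.
\end{equation}

\begin{definition}
Let $E$ be compact, and let $f$ be a field with $f\in\D$ or $\|f\|_*<+\infty$. We denote by $W_Ef$ the minimizer of $a(w,w)$ among the $w\in\D$ with $w=f$ q.e. on $E$. We set
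\[
b_E(f,g)=a(W_Ef,W_Eg).
\]
The {\it matrix capacity} $\CC(E)$ is the symmetric matrix such that $U'\cdot\CC(E)\,U=b_E(U,U')$ for all constant vectors $U,U'$.
\end{definition}

The field $W_Ef$ is characterized by its values on $E$, together with its $a$-orthogonality to the fields of $\D$ which vanish on $E$. Thus $W_E$ acts on $\D$ as an orthogonal projection. Also, $b_E(f,g)=a(W_Ef,w)$ for every $w\in\D$ which equals $g$ on $E$.

\begin{lemma}\label{lm:ext}
We have
\[
\|\nabla W_Ef\|_2\le C\,\capa(E)^{1/2}\,\|f\|_*,\qquad |b_E(f,g)|\le C\,\capa(E)\,\|f\|_*\,\|g\|_*,
\]
and
\begin{equation}\label{gain}
\|W_Ef\|_{L^2(B_2)}\le C\,\capa(E)\,\|f\|_*.
\end{equation}
\end{lemma}

\begin{proof}
The field $\varphi_E\,f$ is a competitor, and by Sobolev's inequality
\begin{equation}\label{product}
\|\nabla(\varphi_E\,f)\|_2\le\|\nabla\varphi_E\|_2\,\|f\|_\infty+\|\varphi_E\|_6\,\|\nabla f\|_3\le C\,\capa(E)^{1/2}\,\|f\|_*.
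\end{equation}
This proves the first two estimates. For $z\in L^2$ supported in $B_2$, we have
\[
\int W_Ef\cdot z\,dx=a(W_Ef,\Phi*z)=b_E(f,\Phi*z).
\]
Thus \eqref{gain} follows from the second estimate and \eqref{potential}.
\end{proof}

\subsection{Bounds on the anisotropy}
We will need the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}, see also \cite[Chapter 12]{CS}. Let $v_1,v_2\ge0$ be continuous and subharmonic in $\R^3$, with $v_1\,v_2\equiv0$ and $v_1(x_0)=v_2(x_0)=0$. Then the function
\begin{equation}\label{ACF}
r\mapsto\prod_{i=1}^2\left(\frac1{r^2}\int_{|x-x_0|<r}\frac{|\nabla v_i|^2}{|x-x_0|}\,dx\right)
\end{equation}
is nondecreasing.

\begin{proposition}\label{prop:bounds}
For every compact set $E$ and every unit vector $e$, we have
\[
\begin{aligned}
k\,\capa(E)&\le e\cdot\CC(E)\,e\le\capa(E),&&\text{if }-1<\alpha\le0,\\
\capa(E)&\le e\cdot\CC(E)\,e\le4\,\capa(E),&&\text{if }\alpha\ge0.
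\end{aligned}
\]
\end{proposition}

\begin{proof}
{\bf Case $\alpha\le0$.} The upper bound follows by testing with $\varphi_E\,e$. For the lower bound, let $\mu=-\Delta\varphi_E$ be the equilibrium measure. Its mass and its Newtonian energy are both equal to $\capa(E)$. The field $z=\Phi*(\mu\,e)\in\D$ satisfies $a(z,w)=\int w\cdot e\,d\mu$ for $w\in\D$. Since $k\le1$, formula \eqref{kelvin} gives
\[
a(z,z)=\iint e\cdot\Phi(x-y)\,e\,d\mu(x)\,d\mu(y)\le\frac{\capa(E)}k.
\]
As $a(z,W_Ee)=\capa(E)$, we conclude by the Cauchy-Schwarz inequality.

\vskip.2cm\noindent
{\bf Case $\alpha\ge0$.} The lower bound follows from $a(w,w)\ge\|\nabla(w\cdot e)\|_2^2$. For the upper bound, observe that $\CC(E)$ increases with $E$. By outer regularity of the capacity, we can then suppose that $E$ is the closure of a smooth open set. Filling the cavities does not change $\capa(E)$, so we can also suppose that its complement is connected.

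Let $h$ and $g$ vanish on $E$ and be harmonic outside, with $h\to1$ and $g-e\cdot x\to0$ at infinity. They are Lipschitz on $\R^3$ and smooth up to $\partial E$ from outside, and $h>0$ outside $E$. We set
\[
J=h\,\nabla g-g\,\nabla h.
\]
This field is Lipschitz, divergence free and zero on $E$. At infinity, $J-e=O(|x|^{-1})$ and $\nabla J=O(|x|^{-2})$. Thus $e-J$ is a competitor, and \eqref{curl} gives
\begin{equation}\label{wronski}
e\cdot\CC(E)\,e\le\|\curl J\|_2^2=4\int_{\R^3}|\nabla h\times\nabla g|^2\,dx.
\end{equation}
We fix $x_0\notin E$ and set $v=g-\frac{g(x_0)}{h(x_0)}\,h$. The positive and negative parts of $v$ are continuous, and each is harmonic where it is not zero. Thus they are subharmonic, and both vanish at $x_0$. For this pair, the function \eqref{ACF} tends to $\pi^2\,|\nabla v(x_0)|^4$ as $r\to0$. It tends to $\pi^2$ as $r\to\infty$, because $\nabla v\to e$ at infinity. Hence $|\nabla v(x_0)|\le1$, and at the point $x_0$ we get
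\[
|\nabla h\times\nabla g|=|\nabla h\times\nabla v|\le|\nabla h|.
\]
Since $\|\nabla h\|_2^2=\capa(E)$, the conclusion follows from \eqref{wronski}.
\end{proof}

\begin{corollary}\label{coro:angle}
Let $\alpha>\alpha_*$. For every compact set $E$, every $x\ne0$ and every $U\in\R^3$,
\[
\Phi(x)\,U\cdot\CC(E)\,U\ge c\,\frac{\capa(E)}{|x|}\,|U|^2.
\]
\end{corollary}

\begin{proof}
If a symmetric matrix $S$ has eigenvalues in $[s_1,s_2]\subseteq(0,+\infty)$, then
\[
\left|S\,U-\frac{s_1+s_2}2\,U\right|\le\frac{s_2-s_1}2\,|U|.
\]
Thus the angle between $S\,U$ and $U$ is at most $\arcsin\frac{s_2-s_1}{s_2+s_1}$. We apply this to both matrices. For $\alpha\ge0$, the angle between $\Phi(x)\,U$ and $\CC(E)\,U$ is at most $\arcsin(1/3)+\arcsin(3/5)<\pi/2$. For $\alpha<0$ it is at most $2\arcsin\frac{1-k}{1+k}$, which is less than $\pi/2$ when $k>3-2\sqrt2$. The lengths of the two vectors are bounded from below by \eqref{kelvin} and Proposition \ref{prop:bounds}.
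\end{proof}

\subsection{Needles}
Ellipsoids can be treated explicitly, by Newton's argument for homoeoids. The corresponding formula for viscous flow goes back to Oberbeck \cite{Ob}.

\begin{lemma}\label{lm:needle}
Let $E=T(\overline{B_1})$, with $T$ linear and invertible. Let $\mu$ be the image under $T$ of the normalized surface measure of $\mathbb S^2$. Then
\[
W_EU=(\Phi*\mu)\,\CC(E)\,U,\qquad\text{for every }U\in\R^3.
\]
Moreover, let $d$ be a unit vector, and let $E_\tau$ be the spheroid with semiaxis $1$ along $d$ and the other two semiaxes equal to $\tau$. Then
\[
\lim_{\tau\searrow0}\frac{\CC(E_\tau)}{\capa(E_\tau)}=k\,M_d^{-1}.
\]
\end{lemma}

\begin{proof}
Fix $|x|<1$ and parametrize the sphere by $y=x+t(\omega)\,\omega$, with $\omega\in\mathbb S^2$ and $t(\omega)>0$. The area element is $t^2\,d\omega/\cos\vartheta$, where $\vartheta$ is the angle between $\omega$ and $y$. The directions $\pm\omega$ give the same angle, and $t(\omega)+t(-\omega)=2\cos\vartheta$. Since $\Phi$ is even and homogeneous of degree $-1$, we get
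\[
(\Phi*\mu)(Tx)=\fint_{\mathbb S^2}\Phi(T\omega)\,\frac{t(\omega)}{\cos\vartheta}\,d\omega=\fint_{\mathbb S^2}\Phi(T\omega)\,d\omega=:S.
\]
The potential $\Phi*\mu$ is continuous, so it equals $S$ on the whole of $E$. Hence $W_EU=(\Phi*\mu)\,S^{-1}U$ and $\CC(E)=S^{-1}$. The case $\alpha=0$ gives $\capa(E)^{-1}=\fint(4\,\pi\,|T\omega|)^{-1}d\omega$.

It follows that $k\,\capa(E)\,\CC(E)^{-1}$ is the average of $M_{T\omega/|T\omega|}$ over $\mathbb S^2$, with the weight $1/|T\omega|$. For $E_\tau$, the total weight $\fint|T\omega|^{-1}d\omega$ diverges as $\tau\searrow0$. For every fixed $N$, the set $\{|\omega\cdot d|\le N\tau\}$ contributes at most $N$ to it, because $|T\omega|\ge\tau$. Outside this set, $T\omega/|T\omega|$ is within $C/N$ of $\pm d$. Thus the average converges to $M_d$.
\end{proof}

\section{Tiling a set of small capacity}\label{sec:4}

The next result is the main technical step. The corridors in its proof are selected by De Giorgi's averaging argument.

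\begin{proposition}\label{prop:split}
Let $\alpha>-1$. For every integer $n\ge2$ there is $\varepsilon_n>0$ with the following property. Let $E\subseteq\overline{B_1}$ be compact, with $\kappa:=\capa(E)\le\varepsilon_n$. Let $f,g\in C^\infty_0(B_1;\R^3)$ have $C^1$ norm at most $1$. Then $E$ is the union of a compact set $E''$ and of finitely many nonempty compact sets $E_Q$, such that
\[
\capa(E'')\le C\,\frac\kappa n,\qquad \mathrm{diam}(E_Q)\le\frac2n,
\]
and, for any choice of points $x_Q\in E_Q$,
\[
\Big|b_E(f,g)-\sum_Qg(x_Q)\cdot\CC(E_Q)\,f(x_Q)\Big|\le C\,\frac{\kappa}{\sqrt n}.
\]
\end{proposition}

\begin{proof}
We set $s=n^{-2}$ and $w=W_Ef$. We require $\varepsilon_n\le n^{-5}$, so that
\begin{equation}\label{small}
\frac\kappa s\le\sqrt{\frac\kappa n}.
\end{equation}

\noindent{\bf 1. The tiling.} We tile $\R^3$ with the cubes $q=s\,(\mathbf j+[0,1]^3)$, for $\mathbf j\in\mathbb Z^3$, and denote by $q^*$ the doubled cubes. By Sobolev's inequality, $\fint_{q^*}\varphi_E\le C\sqrt{\kappa/s}$. This is at most $1/2$, if $\varepsilon_n$ is small. Lemma \ref{lm:MP} applied to $1-\varphi_E$ then gives
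\begin{equation}\label{tile}
\capa(E\cap q)\le C\int_{q^*}|\nabla\varphi_E|^2\,dx,\qquad\text{and thus}\qquad\sum_q\capa(E\cap q)\le C\,\kappa.
\end{equation}
For $i\in\{1,\dots,n\}$, consider the cubes for which some coordinate of $\mathbf j$ is congruent to $i$ modulo $n$. Let $S_i$ be their union, and $S_i^*$ the union of their doubles. A point belongs to at most $9$ of the sets $S_i^*$. By Lemma \ref{lm:ext}, we can choose $i$ such that
\begin{equation}\label{corridor}
\int_{S_i^*}\big(|\nabla\varphi_E|^2+|\nabla w|^2\big)\,dx\le C\,\frac\kappa n.
\end{equation}
We set $E''=E\cap S_i$. By \eqref{tile} and \eqref{corridor}, we have $\capa(E'')\le C\,\kappa/n$.

The remaining cubes form closed cubic blocks $Q$, of side less than $1/n$ and at mutual distance at least $s$. We keep the blocks which meet $E$, and set $E_Q=E\cap Q$ and $E'=\bigcup_QE_Q$. By \eqref{tile},
\begin{equation}\label{quasiadd}
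\sum_Q\capa(E_Q)\le C\,\kappa.
\end{equation}

\noindent{\bf 2. Removal of the corridors.} The field $\zeta=w-W_{E'}f$ vanishes on $E'$. Let $\beta$ be a cut-off function equal to $1$ on $S_i\cap\overline{B_1}$, supported in $S_i^*\cap B_2$ and with $|\nabla\beta|\le C/s$. Then $(1-\beta)\,\zeta$ vanishes on $E$. By orthogonality,
\[
a(\zeta,\zeta)=a(w,\zeta)=a(w,\beta\,\zeta)\le C\,\|\nabla w\|_{L^2(S_i^*)}\left(\|\nabla\zeta\|_2+\frac1s\,\|\zeta\|_{L^2(B_2)}\right).
\]
By \eqref{gain} we have $\|\zeta\|_{L^2(B_2)}\le C\,\kappa$. In view of \eqref{small} and \eqref{corridor}, we get
\begin{equation}\label{step2}
\|\nabla(w-W_{E'}f)\|_2\le C\sqrt{\kappa/n}.
\end{equation}

\noindent{\bf 3. Separation of the blocks.} Let $w_Q=W_{E_Q}f$. Let $\beta_Q$ be a cut-off function equal to $1$ on $E_Q$, vanishing at distance $s/2$ or more from $E_Q$ and with $|\nabla\beta_Q|\le C/s$. We use \eqref{IMS} with $\eta=1-\beta_Q$ and $v=w_Q$. The first term on its right-hand side is zero, so that by \eqref{gain}
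\[
\|\nabla((1-\beta_Q)\,w_Q)\|_2\le\frac Cs\,\|w_Q\|_{L^2(B_2)}\le\frac Cs\,\capa(E_Q).
\]
We set $Y=\sum_Qw_Q$ and $Z=\sum_Q\beta_Q\,w_Q$. By \eqref{quasiadd}, we have $\|\nabla(Z-Y)\|_2\le C\,\kappa/s$. Now $Z=f$ on $E'$, and $Y$ is orthogonal to the fields which vanish on $E'$. Hence $W_{E'}f-Y=W_{E'}(Z-Y)$. Since $W_{E'}$ is a projection, \eqref{small} and \eqref{step2} give
\[
\|\nabla(w-Y)\|_2\le C\sqrt{\kappa/n}.
\]
We pair $w-Y$ with $W_Eg$, and recall that $a(w_Q,W_Eg)=b_{E_Q}(f,g)$. This yields
\[
\Big|b_E(f,g)-\sum_Qb_{E_Q}(f,g)\Big|\le C\,\frac\kappa{\sqrt n}.
\]

\noindent{\bf 4. Freezing the data.} We multiply $f-f(x_Q)$ by a cut-off function at scale $1/n$. This gives a field with the same values on $E_Q$ and with $\|\cdot\|_*$ norm at most $C/n$. The same applies to $g$. By Lemma \ref{lm:ext},
\[
\big|b_{E_Q}(f,g)-g(x_Q)\cdot\CC(E_Q)\,f(x_Q)\big|\le\frac Cn\,\capa(E_Q).
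\]
We sum over $Q$ and use \eqref{quasiadd}.
\end{proof}

\section{From one scale to the next}\label{sec:5}

We fix a smooth nondecreasing function $\chi$, with $\chi=0$ on $[0,1/4]$, $\chi(1/3)=1/2$ and $\chi=1$ on $[1/2,+\infty)$. For a field $u\in H^1(B_r;\R^3)$ we define the number $\E(r)$ and the vector $U(r)$ by
\[
\E(r)=\frac1r\int_{B_r}|\nabla u|^2\,dx,\qquad U(r)\cdot e=\int_{B_r}u\cdot L\left(\chi\Big(\frac{|x|}r\Big)\,\Phi\,e\right)dx,\quad\text{for }e\in\R^3.
\]
The kernel in the last integral is smooth, supported in $\overline{B_{r/2}}$ and bounded by $C\,|e|/r^3$. Its integral is $e$, because $L((1-\chi(|x|/r))\,\Phi\,e)$ is a compactly supported distribution with zero integral. Thus $U(r)$ is an average of $u$ which reproduces constants. In particular,
\begin{equation}\label{average}
|U(r)|^2\le C\fint_{B_r}|u|^2\,dx,\qquad\fint_{B_r}|u-U(r)|^2\,dx\le C\,\E(r).
\end{equation}
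We also fix $\eta\in C^\infty_0(B_1)$ with $\eta=1$ on $B_{3/4}$. For $0<\theta\le1/4$, we set
\[
\psi(x)=\chi(|x|/\theta)-\chi(|x|),\qquad A_\theta=\{\theta/3\le|x|\le1/3\}.
\]
Then $\psi\ge0$ is supported in $\{\theta/4\le|x|\le1/2\}$, and $\psi\ge1/2$ on $A_\theta$.

\begin{lemma}\label{lm:scale}
For every $\alpha>-1$ there is $\theta=\theta(\alpha)\le1/4$ with the following property. Let $u$ be a solution in $B_r$, and write $U=U(r)$, $\E=\E(r)$ and $\gamma=\gamma(r)$. Then
\begin{equation}\label{recE}
\E(\theta\,r)\le\frac14\,\E+C\,\gamma\,\big(|U|^2+\E\big),
\end{equation}
and
\begin{equation}\label{recU}
|U(\theta\,r)-U|\le C\,\gamma\,\big(|U|+\sqrt\E\big).
\end{equation}
Suppose in addition that $\alpha>\alpha_*$. There is $c_0=c_0(\alpha)>0$ such that for every $0<\delta\le1$, if $\gamma$ is small enough in terms of $\delta$ and $\alpha$, then
\begin{equation}\label{recsign}
|U(\theta\,r)|^2\le\left(1-c_0\,\frac{\capa(K\cap r\,A_\theta)}r+4\,\delta\,\gamma\right)|U|^2+\frac C\delta\,\gamma\,\E.
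\end{equation}
\end{lemma}

\begin{proof}
By scaling we take $r=1$. We set $E=K\cap\overline{B_1}$, so that $\capa(E)=\gamma$.

\vskip.2cm\noindent{\bf 1. A representation formula.} The commutator $G[z]=L(\eta\,z)-\eta\,Lz$ is a first order operator, with coefficients supported in $B_1\setminus B_{3/4}$. For $z\in H^1(B_1;\R^3)$ and $\zeta\in\D$,
\[
a(\eta\,z,\zeta)=a(z,\eta\,\zeta)+\int G[z]\cdot\zeta\,dx.
\]
We have $\Phi*G[u]=\eta\,U+v$, where $v=\Phi*G[u-U]$. By \eqref{average}, $\|G[u-U]\|_2\le C\sqrt\E$. Hence, by \eqref{potential} and the position of the support,
\[
\|v\|_*+\|\nabla v\|_{L^\infty(B_{1/2})}\le C\sqrt\E.
\]
Let $w=\eta\,U+v-\eta\,u$. For every $\zeta\in\D$ we have
\begin{equation}\label{reaction}
a(w,\zeta)=-a(u,\eta\,\zeta).
\end{equation}
The right-hand side is zero if $\zeta$ vanishes on $E$. Since $u=0$ on $E$, we conclude that $w=W_E(\eta\,U+v)$.

\vskip.2cm\noindent{\bf 2. Proof of \eqref{recE} and \eqref{recU}.} On $B_{1/2}$ we have $\nabla u=\nabla v-\nabla w$. By Lemma \ref{lm:ext},
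\[
\E(\theta)\le C\,\theta^2\,\E+\frac C\theta\,\gamma\,\big(|U|^2+\E\big),
\]
with $C$ independent of $\theta$. We fix $\theta$ with $C\,\theta^2\le1/4$ and obtain \eqref{recE}. Next, by the definition of $U(r)$ and by \eqref{reaction},
\begin{equation}\label{increment}
(U(\theta)-U)\cdot e=a(u,\psi\,\Phi\,e)=-b_E(\eta\,U+v,\psi\,\Phi\,e).
\end{equation}
Lemma \ref{lm:ext} now gives \eqref{recU}.

\vskip.2cm\noindent{\bf 3. Proof of \eqref{recsign}.} We take $e=U$ in \eqref{increment} and use \eqref{recU}. This gives
\begin{equation}\label{square}
|U(\theta)|^2\le|U|^2-2\,b_E(\eta\,U,\psi\,\Phi\,U)+C\,\gamma\,|U|\sqrt\E+C\,\gamma^2\,\big(|U|^2+\E\big).
\end{equation}
We apply Proposition \ref{prop:split} to suitable multiples of $\eta\,U$ and $\psi\,\Phi\,U$, and then Corollary \ref{coro:angle}. Since $\eta=1$ on the support of $\psi$, for $\gamma\le\varepsilon_n$ we get
\[
b_E(\eta\,U,\psi\,\Phi\,U)\ge\Big(c\sum_Q\psi(x_Q)\,\capa(E_Q)-C\,\frac\gamma{\sqrt n}\Big)\,|U|^2.
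\]
For $n$ large, $\psi(x_Q)\ge1/4$ whenever $E_Q$ meets $A_\theta$. These sets $E_Q$, together with $E''$, cover $K\cap A_\theta$. By subadditivity, if $n$ is large in terms of $\delta$, then
\[
b_E(\eta\,U,\psi\,\Phi\,U)\ge\Big(\frac c4\,\capa(K\cap A_\theta)-\delta\,\gamma\Big)\,|U|^2.
\]
We insert this in \eqref{square}. Finally, we use $C\,|U|\sqrt\E\le\delta\,|U|^2+C^2\,\E/\delta$, and we require $C\,\gamma\le\delta$.
\end{proof}

\section{A weighted inequality}\label{sec:6}

\begin{proposition}\label{prop:weight}
Let $\alpha_-<\alpha<\alpha_+$. For every $v\in C^\infty_0(\R^3;\R^3)$ we have
\[
\int_{\R^3}Lv\cdot\Phi\,v\,dx\ge\frac12\,|v(0)|^2+c\int_{\R^3}\frac{|\nabla v|^2}{|x|}\,dx.
\]
\end{proposition}

\begin{proof}
{\bf 1. Separation of variables.} We first suppose that $v$ vanishes near the origin. In the coordinates $x=e^t\,\omega$,
\begin{equation}\label{cylinder}
4\,\pi\,k\int_{\R^3}Lv\cdot\Phi\,v\,dx=\int_\R\int_{\mathbb S^2}|x|^2\,Lv\cdot M_\omega\,v\,d\omega\,dt.
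\end{equation}
For $\alpha=0$ this quantity equals $\int|\nabla v|^2/|x|\,dx$, since $1/|x|$ is harmonic on the support of $v$.

Let $Y$ run over an orthonormal basis of real spherical harmonics. If $Y$ has degree $\ell$, set $\Lambda=\ell\,(\ell+1)$ and
\[
Y_1=Y\,\omega,\qquad Y_2=\frac{\nabla_{\mathbb S}Y}{\sqrt\Lambda},\qquad Y_3=\omega\times Y_2,
\]
where the last two are absent for $\ell=0$. These fields form an orthonormal basis of $L^2(\mathbb S^2;\R^3)$, in which $M_\omega$ acts as $\mathrm{diag}(k,1,1)$. For $u=|x|^\lambda\sum_iz_i\,Y_i$, the usual formulas in spherical coordinates give
\[
\begin{split}
-|x|^{2-\lambda}\,\Delta u&=\big(\Lambda-\lambda\,(\lambda+1)\big)\sum_iz_i\,Y_i+2\,(z_1-\sqrt\Lambda\,z_2)\,Y_1-2\sqrt\Lambda\,z_1\,Y_2,\\
|x|^{2-\lambda}\,\nabla\dive u&=\big((\lambda+2)\,z_1-\sqrt\Lambda\,z_2\big)\,\big((\lambda-1)\,Y_1+\sqrt\Lambda\,Y_2\big).
\end{split}
\]
We take the Fourier transform in $t$, which amounts to choosing $\lambda=\mathrm i\,\tau$. Then \eqref{cylinder} splits into Hermitian forms in $(z_1,z_2,z_3)$. The component $z_3$ contributes $(\Lambda+\tau^2)\,|z_3|^2$, for every $\alpha$. The pair $(z_1,z_2)$ contributes the form with matrix
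\[
H=\begin{pmatrix}k\,(\Lambda+2\,m+m\,\tau^2)&\sqrt\Lambda\,(-2\,m+\mathrm i\,b\,\tau)\\ \sqrt\Lambda\,(-2\,m-\mathrm i\,b\,\tau)&m\,\Lambda+\tau^2\end{pmatrix},\qquad b=\frac{(k+1)\,\alpha}2.
\]
Here we used $k\,(m+1)=2\,m$. The same identity gives
\begin{equation}\label{det}
\frac{\det H}{k\,m}=\Lambda\,(\Lambda-2)+(2+q\,\Lambda)\,\tau^2+\tau^4,\qquad q=\frac{m^2+1}m-\frac{(m-1)^2\,(3\,m+1)^2}{8\,m^2\,(m+1)}.
\end{equation}
In terms of the polynomial \eqref{poly},
\[
q+1=-\frac{P(m)}{8\,m^2\,(m+1)}.
\]
Thus our assumption on $\alpha$ means exactly that $q>-1$.

\vskip.2cm\noindent{\bf 2. Comparison with $\alpha=0$.} Let $H^0$ be the matrix $H$ for $\alpha=0$. We claim that $H\ge c\,H^0$, uniformly in $\ell$ and $\tau$.

For $\ell=0$ only the first entry matters, and $H_{11}=k\,m\,H^0_{11}$. For $\ell\ge2$ we have $\Lambda\ge6$, so that
\[
\frac{\det H}{k\,m}\ge\frac23\,\Lambda^2-\Lambda\,\tau^2+\tau^4\ge c\,(\Lambda+\tau^2)^2.
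\]
The trace of $H$ is positive and at most $C\,(\Lambda+\tau^2)$. Hence $H\ge c\,(\Lambda+\tau^2)\,\mathrm{Id}\ge c'\,H^0$.

For $\ell=1$ and $\tau=0$, we have $H=m\,H^0$ and $\det H^0=0$. It follows that for $\ell=1$
\[
\det(H-\varepsilon\,H^0)=A_\varepsilon\,\tau^2+A'_\varepsilon\,\tau^4,
\]
with coefficients depending continuously on $\varepsilon$. By \eqref{det}, $A_0=2\,k\,m\,(1+q)>0$ and $A'_0=k\,m>0$. Thus for small $\varepsilon>0$ the determinant is nonnegative and the diagonal entries are positive, for all $\tau$. This proves the claim, and hence the result for $v$ vanishing near the origin.

\vskip.2cm\noindent{\bf 3. The value at the origin.} Let $v$ be general and $e=v(0)$. Take a smooth function $\beta_1$ with $\beta_1=0$ on $(-\infty,-2]$ and $\beta_1=1$ on $[-1,+\infty)$. Set $\beta(t)=\beta_1(t/T)$, where $t=\log|x|$. Since $v=e+O(|x|)$, as $T\to+\infty$ we have
\[
\int L(\beta\,v)\cdot\Phi\,\beta\,v\,dx=\int Lv\cdot\Phi\,v\,dx+\int L(\beta\,e)\cdot\Phi\,\beta\,e\,dx+o(1).
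\]
We can write $|x|^2\,L(\beta\,e)=\beta'(t)\,p_1(\omega)+\beta''(t)\,p_2(\omega)$, with $p_1,p_2$ independent of $\beta$. Moreover,
\[
\int\beta'\,dt=1,\qquad\int\beta''\,dt=0,\qquad\int\beta\,\beta'\,dt=\frac12,\qquad\int\beta\,\beta''\,dt=O(1/T).
\]
Therefore
\[
\int L(\beta\,e)\cdot\Phi\,\beta\,e\,dx=\frac12\int L(\beta\,e)\cdot\Phi\,e\,dx+o(1)=-\frac12\,|e|^2+o(1).
\]
In the last equality we used that $(1-\beta)\,e$ is a test field with value $e$ at the origin. We apply the previous steps to $\beta\,v$ and let $T\to+\infty$.
\end{proof}

\begin{remark}
If $\alpha\notin[\alpha_-,\alpha_+]$, then \eqref{det} is negative for $\ell=1$ and small $\tau\ne0$, so the form \eqref{cylinder} takes negative values. Thus positivity with the weight $\Phi$ cannot give a larger open interval in Theorem \ref{thm:suff}.
\end{remark}

\begin{corollary}\label{coro:weight}
Let $\alpha_-<\alpha<\alpha_+$ and let $u$ be a solution in $B_{2r}$. We set
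\[
N(r)=\sup_{\Omega\cap B_{r/2}}|u|^2,\qquad I(r)=\int_{B_r}\frac{|\nabla u|^2}{|x|}\,dx.
\]
Then
\[
N(r)+I(r)\le\frac C{r^3}\int_{B_{2r}\setminus B_r}\big(|u|^2+r^2\,|\nabla u|^2\big)\,dx.
\]
\end{corollary}

\begin{proof}
Let $y\in\Omega\cap B_{r/2}$ and $\Phi_y=\Phi(\cdot-y)$. Take $\beta\in C^\infty_0(B_{2r})$ equal to $1$ on $B_r$, with $|\nabla\beta|\le C/r$. The field $\beta\,u$ is smooth near $y$. By mollifying it away from $y$, we get from Proposition \ref{prop:weight}
\[
\frac12\,|u(y)|^2+c\int_{B_r}\frac{|\nabla u|^2}{|x-y|}\,dx\le a(\beta\,u,\Phi_y\,\beta\,u).
\]
On the other hand, $a(u,\Phi_y\,\beta^2\,u)=0$. Indeed, the second argument is the sum of an element of $H^1_0(\Omega\cap B_{2r})$ and of a $W^{1,1}$ field supported near $y$, where $u$ is a classical solution. The difference between the two expressions only involves the support of $\nabla\beta$, where $|\Phi_y|+r\,|\nabla\Phi_y|\le C/r$. It is thus bounded by the right-hand side of the statement. Taking the supremum over $y$ gives the bound for $N(r)$. Letting $y\to0$ and using Fatou's lemma gives the bound for $I(r)$.
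\end{proof}

\section{Proof of the positive results}\label{sec:7}

In the next two subsections, $\theta$ is the number given by Lemma \ref{lm:scale}. For $r_j=\theta^j\,r_0$ we write $U_j=U(r_j)$, $\E_j=\E(r_j)$ and $\gamma_j=\gamma(r_j)$.

\subsection{Proof of Theorem \ref{thm:nec}}
Let $0<\varepsilon<1$. Since \eqref{wiener} fails, by Lemma \ref{lm:sums} we can choose $r_0$ such that
\[
\gamma(2\,r_0)+\sum_{j\ge0}\gamma_j\le\varepsilon.
\]
Let $e$ be a unit vector. Let $\beta\in C^\infty_0(B_{2r_0})$ equal $1$ on $B_{3r_0/2}$, with $|\nabla\beta|\le C/r_0$. Let $u$ be the $a$-orthogonal projection of $\beta\,e$ on $H^1_0(\Omega;\R^3)$, which solves \eqref{problem} with datum $L(\beta\,e)$. For $E=K\cap\overline{B_{2r_0}}$, the field $(1-\varphi_E)\,\beta\,e$ belongs to $H^1_0(\Omega;\R^3)$. Thus \eqref{product} gives $\|\nabla(u-\beta\,e)\|_2^2\le C\,\varepsilon\,r_0$. By Sobolev's inequality and \eqref{average},
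\begin{equation}\label{start}
\E_0+|U_0-e|^2\le C\,\varepsilon.
\end{equation}
We now replace $L(\beta\,e)$ by a datum $F\in C^\infty_0(\Omega\setminus\overline{B_{r_0}};\R^3)$ which is close to it in $L^2(\Omega)$. The corresponding solution, still called $u$, is a solution in $B_{r_0}$. It satisfies \eqref{start} with a doubled constant.

By \eqref{recE} and \eqref{recU}, the quantity $|U_j|^2+\E_j$ grows at most by a factor $1+C\,\gamma_j$ at each step. It is thus bounded by $C$. By \eqref{recU} again, $|U_j-U_0|\le C\,\varepsilon$ for every $j$. For $\varepsilon$ small we get $|U_j|\ge1/2$, and \eqref{average} shows that $\fint_{B_{r_j}}|u|^2$ does not tend to zero. \qed

\subsection{Proof of Theorem \ref{thm:thin}}
We take $r_0=R/2$ and set $\widehat\gamma_j=\capa(K\cap r_j\,A_\theta)/r_j\le\gamma_j$. Let $0<\delta\le1$. If $\varepsilon_0$ is small in terms of $\delta$ and $\alpha$, Lemma \ref{lm:scale} gives
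\[
|U_{j+1}|^2\le(1-c_0\,\widehat\gamma_j+4\,\delta\,\gamma_j)\,|U_j|^2+\frac{C\,\varepsilon_0}\delta\,\E_j,\qquad\E_{j+1}\le\frac12\,\E_j+C_1\,\gamma_j\,|U_j|^2,
\]
for some $C_1=C_1(\alpha)$. We consider the combination
\[
V_j=|U_j|^2+\frac\delta{C_1}\,\E_j.
\]
We further decrease $\varepsilon_0$, so that $C\,C_1\,\varepsilon_0/\delta^2\le1/4$ and $c_0\,\varepsilon_0\le1/4$. Then
\[
V_{j+1}\le(1-c_0\,\widehat\gamma_j+5\,\delta\,\gamma_j)\,|U_j|^2+\frac34\,\frac\delta{C_1}\,\E_j\le(1-c_0\,\widehat\gamma_j+5\,\delta\,\gamma_j)\,V_j.
\]
We use Lemma \ref{lm:sums} with initial radii $r_0$ and $r_0/3$. Since $\gamma\le4\,\pi$, both $1+\sum_{j<n}\widehat\gamma_j$ and $1+\sum_{j<n}\gamma_j$ are comparable with $1+\W(r_n,R)$. We can thus fix $\delta=\delta(\alpha)$ so small that
\[
V_n\le C\,e^{-c\,\W(r_n,R)}\,V_0.
\]
By \eqref{average} and \eqref{cacc}, we have $\fint_{B_{r_n}}|u|^2\le C\,V_n$ and $V_0\le C\fint_{B_R}|u|^2$. This proves the estimate for $r=r_n$, and the other radii follow by increasing $C$.

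The solution of \eqref{problem} is a solution in $B_R$ for all small $R$. Thus the last assertion follows from the estimate and Theorem \ref{thm:nec}. \qed

\subsection{Proof of Theorem \ref{thm:suff}}
We now set
\[
r_j=2^{-j}\,\frac R{16},\qquad I_j=I(4\,r_j),\qquad\widehat\gamma_j=\frac{\capa(K\cap\{r_j\le|x|\le2\,r_j\})}{r_j},\qquad\Sigma_n=\sum_{j<n}\widehat\gamma_j.
\]
By Corollary \ref{coro:weight} and \eqref{cacc},
\begin{equation}\label{top}
N(R/4)+I_0\le C\fint_{B_R}|u|^2\,dx.
\end{equation}
We multiply the estimate of Corollary \ref{coro:weight} for $r=r_j$ by $\widehat\gamma_j\le8\,\pi$, and apply Lemma \ref{lm:MP} on the shell. Since $I_{j+3}=I(r_j/2)$, this gives
\begin{equation}\label{hole}
\widehat\gamma_j\,\big(N(r_j)+I_{j+3}\big)\le C\,(I_j-I_{j+3}).
\end{equation}
In particular $I_{j+3}\le e^{-c\,\widehat\gamma_j}\,I_j$, whence $I_n\,I_{n+1}\,I_{n+2}\le e^{-c\,\Sigma_n}\,I_0^3$. The sequence $I_n$ is nonincreasing, so that $I_n\le C\,e^{-c\,\Sigma_n}\,I_0$ with new constants.

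Suppose that $\Sigma_n\ge1$, and let $l<n$ be the largest index with $\Sigma_n-\Sigma_l\ge1$. Then $\Sigma_l\ge\Sigma_n-1-8\,\pi$. We sum \eqref{hole} over $l\le j<n$ and use the monotonicity of $N$, so as to get
\[
N(r_n)\le\sum_{j=l}^{n-1}\widehat\gamma_j\,N(r_j)\le C\,I_l\le C\,e^{-c\,\Sigma_n}\,I_0.
\]
If $\Sigma_n<1$, we simply use $N(r_n)\le N(R/4)$. The estimate of the theorem now follows from \eqref{top} and Lemma \ref{lm:sums}. Together with Theorem \ref{thm:nec}, it gives the characterization of regularity. \qed

\section{Failure of the Wiener test}\label{sec:8}

In this section $-1<\alpha\le\alpha_*$, that is, $0<k\le3-2\sqrt2$. We set
\[
\sigma=\frac{k^2-6\,k+1}{(1+k)^2}.
\]
This number is positive for $\alpha<\alpha_*$, and it is zero for $\alpha=\alpha_*$.

\subsection{The effect of one needle}

\begin{lemma}\label{lm:amplify}
For every $\delta>0$ there is $\kappa(\delta)>0$ with the following property. For every $0<\kappa\le\kappa(\delta)$ and every $U\in\R^3\setminus\{0\}$, there is a closed ellipsoid $E\subseteq B_2\setminus\overline{B_{1/2}}$ such that $\capa(E)=\kappa$ and
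\[
|U-(W_EU)(0)|^2>\Big(1+\frac\kappa{2\,\pi}\,(\sigma-\delta)\Big)\,|U|^2.
\]
\end{lemma}

\begin{proof}
By rotation and linearity, we can take $U=(1,0,0)$. We choose the unit vectors
\[
\omega=\frac{(1,\sqrt k,0)}{\sqrt{1+k}},\qquad d=\frac{(\sqrt k,1,0)}{\sqrt{1+k}}.
\]
Since $M_d^{-1}=\mathrm{Id}+(1/k-1)\,d\otimes d$, we find
\[
M_\omega\,U=\frac{\sqrt k}{1+k}\,(2\sqrt k,\,k-1,\,0),\qquad M_d^{-1}\,U=\frac1{\sqrt k\,(1+k)}\,(2\sqrt k,\,1-k,\,0).
\]
Hence $M_\omega\,U\cdot M_d^{-1}\,U=-\sigma$. Let $E=\omega+t\,E_\tau$, where $E_\tau$ is the spheroid of Lemma \ref{lm:needle} with axis $d$. The ratio $\CC(E)/\capa(E)$ does not depend on $t$. By Lemma \ref{lm:needle} and \eqref{kelvin}, as $t$ and $\tau$ tend to zero,
\[
\frac{U\cdot(W_EU)(0)}{\capa(E)}\longrightarrow\Phi(\omega)\,U\cdot k\,M_d^{-1}\,U=-\frac\sigma{4\,\pi}.
\]
We fix $\tau$ so that the error is less than $\delta/(4\,\pi)$ for all small $t$. As $t$ varies, $\capa(E)=t\,\capa(E_\tau)$ takes all small positive values. We conclude by using $|U-V|^2\ge|U|^2-2\,U\cdot V$.
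\end{proof}

\begin{lemma}\label{lm:shrink}
Let $G$ be a bounded open set containing the origin, and let $F\in C^\infty_0(\R^3\setminus\{0\};\R^3)$. Let $E\subseteq B_2\setminus\overline{B_{1/2}}$ be compact. Let $u$ and $u^\rho$ solve \eqref{problem} in $G$ and in $G\setminus\rho\,E$, respectively. Then, as $\rho\searrow0$,
\[
u^\rho\to u\ \text{ in }H^1,\qquad u^\rho(0)\to U-(W_EU)(0),\qquad\text{where }U=u(0).
\]
\end{lemma}

\begin{proof}
The field $z=u-u^\rho$ minimizes $a(z,z)$ among the fields of $H^1_0(G;\R^3)$ which equal $u$ on $\rho\,E$. We compare it with $\beta(x/\rho)\,u$, where $\beta\in C^\infty_0(B_3)$ equals $1$ on $B_2$. Since $u$ is smooth near the origin, we get $\|\nabla z\|_2^2=O(\rho)$. This proves the first assertion.

It also shows that the fields $Z_\rho(x)=z(\rho\,x)$ are bounded in $\D$. Every weak limit equals $U$ q.e. on $E$, and is $a$-orthogonal to $C^\infty_0(\R^3\setminus E;\R^3)$. Thus it coincides with $W_EU$. Since $LZ_\rho=0$ in $B_{1/2}$, interior estimates give $Z_\rho(0)\to(W_EU)(0)$.
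\end{proof}

\subsection{Proof of Theorem \ref{thm:counter}}

\noindent{\bf 1. The parameters.} For every $i\ge1$ we take an integer $n_i\ge i$ with $1/n_i\le\kappa(2^{-i})$, and we repeat $n_i$ times the pair $(1/n_i,2^{-i})$. This produces a sequence of pairs $(\kappa_n,\delta_n)$ such that
\begin{equation}\label{parameters}
\kappa_n\le\kappa(\delta_n),\qquad\kappa_n\to0,\qquad\sum_n\kappa_n=+\infty,\qquad\sum_n\kappa_n\,\delta_n<+\infty.
\end{equation}

\noindent{\bf 2. The construction.} Let $u_0\in C^\infty_0(B_1;\R^3)$ equal a fixed unit vector on $B_{1/2}$. We set $F=Lu_0$, $\Omega_0=B_1$ and $\rho_0=1$. We define by induction the open sets $\Omega_n\ni0$ and the solutions $u_n$ of \eqref{problem} in $\Omega_n$. We also choose radii $t_n\le1/n$, for $n\ge1$, such that
\[
\fint_{B_{t_n}}|u_n|^2\,dx\ge\frac12\,|u_n(0)|^2>0.
\]
Suppose that step $n-1$ is complete. Let $E_n$ be the ellipsoid of Lemma \ref{lm:amplify} for $\kappa_n$, $\delta_n$ and $U=u_{n-1}(0)$, and set $\Omega_n=\Omega_{n-1}\setminus\rho_n\,E_n$. By Lemma \ref{lm:shrink}, we can choose $\rho_n\le\rho_{n-1}/8$ so small that
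\begin{equation}\label{growth}
|u_n(0)|^2\ge\Big(1+\frac{\kappa_n}{2\,\pi}\,(\sigma-\delta_n)\Big)\,|u_{n-1}(0)|^2,
\end{equation}
and
\begin{equation}\label{cauchy}
\|u_n-u_{n-1}\|_{H^1}\le2^{-n}\,\min\Big\{1,\ \|u_i\|_{L^2(B_{t_i})}\text{ for }1\le i<n\Big\}.
\end{equation}
In particular $u_n(0)\ne0$, and $t_n$ exists by continuity. Finally, we set
\[
\Omega=B_1\setminus\Big(\{0\}\cup\bigcup_{n\ge1}\rho_n\,E_n\Big).
\]
The ellipsoids lie in pairwise disjoint shells contained in $B_{1/4}$. Thus $\Omega$ is open and connected, its boundary is smooth away from the origin, and $F\in C^\infty_0(\Omega;\R^3)$.

\vskip.2cm\noindent{\bf 3. The capacity density.} For $2\,\rho_n\le r\le4\,\rho_n$ we have $\gamma(r)\ge\kappa_n/4$. These intervals are disjoint, so \eqref{wiener} follows from \eqref{parameters}. On the other hand, for $r<1$ subadditivity gives
\[
\gamma(r)\le\frac1r\sum_{\rho_n\le2r}\kappa_n\,\rho_n\le3\sup_{\rho_n\le2r}\kappa_n,
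\]
which tends to zero with $r$.

\vskip.2cm\noindent{\bf 4. The solution.} By \eqref{cauchy}, the fields $u_n$ converge in $H^1_0(B_1;\R^3)$ to a field $u$. It vanishes q.e. on every $\rho_n\,E_n$, and the origin has zero capacity. Hence $u\in H^1_0(\Omega;\R^3)$. Since $\Omega\subseteq\Omega_n$ for every $n$, the field $u$ solves \eqref{problem}. Again by \eqref{cauchy}, we have $\|u-u_n\|_2\le\frac12\,\|u_n\|_{L^2(B_{t_n})}$. By using \eqref{growth}, we obtain
\[
\fint_{B_{t_n}}|u|^2\,dx\ge\frac18\,|u_n(0)|^2\ge\frac18\,\prod_{j=1}^n\Big(1+\frac{\sigma\,\kappa_j}{2\,\pi}\Big)\,\Big(1-\frac{\kappa_j\,\delta_j}{2\,\pi}\Big).
\]
By \eqref{parameters}, the right-hand side is bounded away from zero. If $\alpha<\alpha_*$, then $\sigma>0$ and it diverges to $+\infty$. This concludes the proof. \qed

\end{document}
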